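\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SO}{SO}

\title{Effective Finiteness of Totally Geodesic Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed non-arithmetic hyperbolic $n$-manifold with $n\geq4$. We bound the total volume of the closed totally geodesic hypersurfaces in $M$ by a tower of exponentials in $\vol(M)$, of height depending only on $n$. We also give an algorithm which lists the maximal totally geodesic submanifolds of $M$ in every dimension at least two. The method is to bound the algebraic complexity of the hyperbolic structure and then to compare that structure with one of its Galois conjugates.
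\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

One of the first things one would like to know about a hyperbolic manifold is which smaller hyperbolic manifolds lie inside it. In this paper $M$ is a closed orientable hyperbolic $n$-manifold with $n\geq4$. A \emph{geodesic submanifold} of $M$ is a closed, immersed, totally geodesic submanifold of dimension between $2$ and $n-1$. We regard it as the quotient of a subspace of $\h^n$, called a \emph{lift}, by its full stabiliser. It is \emph{maximal} if it lies in no other geodesic submanifold.

An arithmetic manifold with one geodesic hypersurface has infinitely many. Reid and McMullen asked whether a non-arithmetic manifold can have infinitely many. Fisher, Lafont, Miller and Stover \cite{FLMS} ruled this out for a large class of hybrid manifolds, and Margulis and Mohammadi \cite{MM} did so in dimension $3$. Bader, Fisher, Miller and Stover \cite{BFMS} then proved that in any dimension a non-arithmetic manifold has only finitely many maximal geodesic submanifolds.

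The proofs in \cite{MM} and \cite{BFMS} take a limit along an infinite sequence of submanifolds. They give no bound, and no way to recognise that a list of submanifolds is complete. Bounds have since been obtained for special classes. Lindenstrauss and Mohammadi \cite{LM} treat the $3$-dimensional hybrids of Gromov and Piatetski-Shapiro, and Ohm and Sanchez \cite{OS} treat hypersurfaces in such hybrids in higher dimensions. Both rely on the given decomposition into arithmetic pieces. Hu and Zhang \cite{HZ} study the analogous question for complex submanifolds of ball quotients. On the algorithmic side, Basilio, Lee and Malionek \cite{BLM} find embedded geodesic surfaces in $3$-manifolds.

We give a bound which assumes nothing about how $M$ was built.

\begin{theorem}\label{Main}
For each $n\geq4$ there is a tower of exponentials $E_n$ of fixed height with the following property. If $M$ is a closed non-arithmetic hyperbolic $n$-manifold, then the total volume of all geodesic hypersurfaces in $M$ is at most
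\[E_n(\vol(M)).\]
\end{theorem}

By the Margulis lemma, a bound of the same form holds for the number of hypersurfaces. The volume of $M$ is at most a constant times the number of simplices in any triangulation, so the bound can also be read off from a triangulation. In arbitrary codimension we prove the following.

\begin{theorem}\label{Algorithm}
There is an algorithm which, given a triangulation of a closed non-arithmetic hyperbolic $n$-manifold $M$ with $n\geq4$, lists all maximal geodesic submanifolds of $M$ and then halts. In particular, it decides whether $M$ has a geodesic submanifold.
\end{theorem}

Our starting point is the idea behind Scull's bounded runtime solution of the homeomorphism problem \cite{Scull}, which builds on work of Kuperberg \cite{Kuperberg}. A hyperbolic structure is a solution of a polynomial system of bounded size. By rigidity and a theorem of Grigoriev and Vorobjov, it can therefore be written with algebraic numbers of bounded complexity. Scull uses this to bound the geometry of $M$. We use it to control the Galois conjugates of the structure, and so to replace the compactness arguments of superrigidity by explicit gaps.

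Along the way we prove an equidistribution result, Theorem \ref{Equi}, which holds for every cocompact torsion-free lattice. Its rate is much worse than the polynomial rate of Einsiedler, Margulis and Venkatesh \cite{EMV} for congruence lattices, but it needs no spectral gap on the hypersurfaces.

\subsection{Future Work}
We obtain an explicit bound only for hypersurfaces, and we have not tried to optimise the height of the tower. The algorithm of Theorem \ref{Algorithm} comes with no bound on its runtime, since its termination rests on \cite{BFMS}. An explicit bound in higher codimension and an extension to cusped manifolds are the natural next steps.

\subsection{Outline of the Argument}
Non-arithmeticity provides an unbounded Galois conjugate $\rho$ of the holonomy, over a local field $F$. It comes with a random boundary map $\phi$ from $\partial\h^n$ to $\PP(F^{n+1})$. The normal vector of a geodesic hypersurface is algebraic, so it too has a conjugate, and we show that this conjugate is nearly orthogonal to the values of $\phi$ on the boundary of the hypersurface.

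If the hypersurfaces have very large total volume, they are nearly equidistributed. Then $\phi$ nearly sends every hyperplane to a hyperplane. By studying pencils of hyperplanes we deduce that $\phi$ is nearly projective. Hence $\rho$ has nearly the same squared traces as the holonomy. These are algebraic numbers of bounded complexity, so they agree exactly, which contradicts the choice of $\rho$.

The overall plan follows \cite{MM}, where a boundary map is shown to preserve circles. The use of commuting subgroups and ergodicity comes from Margulis's superrigidity theorem \cite{Margulis}. Other borrowed ideas are credited where they occur.

\section{Outline of the Paper}

In Section \ref{SecPoly} we construct $\rho$ and prove the algebraic estimates. Section \ref{SecEqui} shows that large hypersurfaces equidistribute. In Section \ref{SecBoundary} we study the boundary map, and in Section \ref{SecHyperplanes} we show that it nearly preserves hyperplanes. Section \ref{SecPencils} completes the proof of Theorem \ref{Main}, which does not use the results of \cite{BFMS} on finiteness or superrigidity. Finally, Section \ref{SecAlgorithm} proves Theorem \ref{Algorithm}.

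\section{Polynomial Systems and Galois Conjugates}\label{SecPoly}

The letter $C$ denotes a constant depending only on $n$. We write $E(x,y,\dots)$ for a positive quantity bounded by a tower of exponentials in $\vol(M)+x+y+\cdots$, where the tower depends only on $n$. We write $E$ when there are no further arguments. Both $C$ and $E$ may change from one occurrence to the next.

Let $G=\SO_0(n,1)$ act on $\R^{n+1}$, which has basis $e_0,\dots,e_n$ and bilinear form $\langle x,y\rangle=-x_0y_0+\sum_{i\geq1}x_iy_i$. We use the hyperboloid model with basepoint $o=e_0$, whose stabiliser is $K$. Write $M=\Gamma\backslash\h^n$.

As $n\geq4$, the diameter $D$ of $M$ is at most $C\vol(M)$ \cite{BS}. The injectivity radius is then at least $1/E$, because a geodesic of length $\ell$ has an embedded tube of radius at least $\frac1n\log(1/\ell)-C$ \cite[Theorem 4.8]{ScullSystole}.

Fix a strict Borel fundamental domain $\D$ which contains $o$ and lies within distance $D$ of $o$. The set $S=\{\gamma:d(o,\gamma o)<2D+2\}$ has at most $E$ elements. It generates $\Gamma$, with defining relations of the form $s_1s_2=s_3$ \cite[I.8.10]{BH}. Word length satisfies $|\gamma|\leq d(o,\gamma o)+1$.

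\begin{theorem}[Grigoriev and Vorobjov \cite{GV}]\label{GV}
Consider $\kappa$ polynomial inequalities in $N$ real variables, of degree less than $d$, with rational coefficients of bit size less than $B$. Each connected component of the solution set contains a point with coordinates in a field $\Q(\theta)$ of degree $(\kappa d)^{O(N)}$. The minimal polynomial of $\theta$, and the coordinates written as polynomials in $\theta$, have coefficients of bit size $B(\kappa d)^{O(N)}$.
\end{theorem}

\begin{lemma}\label{Model}
The inclusion of $\Gamma$ is conjugate in $G$ to a representation $\iota$ with entries in a real number field $L$, where the degree of $L$ and the heights of the entries of $\iota(s)$, for $s\in S$, are at most $E$.
\end{lemma}

\begin{proof}
Take a matrix of variables for each $s\in S$. Require that these matrices lie in $G$ and satisfy the relations. This system has size at most $E$, and its solution set is $\mathrm{Hom}(\Gamma,G)$. The conjugacy class of the inclusion is connected. It is open by local rigidity \cite{Weil}, and closed because $\Gamma$ fixes no point at infinity. So it is a component, and Theorem \ref{GV} applies.
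\end{proof}

\begin{remark}\label{Liouville}
A number obtained from these entries and their Galois conjugates by at most $E(x)$ field operations has degree and height at most $E(x)$. By Liouville's inequality, it is either zero or has absolute value between $1/E(x)$ and $E(x)$ at every place.
\end{remark}

Outside Section \ref{SecEqui} we assume from now on that $\Gamma$ is not arithmetic. Let $L_0\subseteq L$ be the field generated by the numbers $\tr\Ad\gamma$.

\begin{lemma}\label{Place}
There is an embedding $\sigma:L\to F$ such that $\rho=\sigma\circ\iota$ has unbounded image and one of the following holds.
\begin{enumerate}
\item $F$ is a finite extension of $\Q_p$, with $p$ and $[F:\Q_p]$ at most $E$.
\item $F=\C$, the map $\sigma$ is not the identity on $L_0$, and some $\gamma_0$ with $|\gamma_0|\leq C$ satisfies $|(\tr\rho(\gamma_0))^2-(\tr\gamma_0)^2|\geq1/E$.
\end{enumerate}
\end{lemma}

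\begin{proof}
If $\Ad\Gamma$ were bounded at every place of $L_0$ other than the given real one, then $\Gamma$ would be arithmetic. This is the standard criterion; see \cite[Chapter IX]{Margulis} or \cite[Section 3]{BFMS}. Choose another place at which it is unbounded, and extend that place to $L$.

If the place is finite, then some entry of some $\iota(s)$ is not integral there, so $p\leq E$.

Otherwise take $F=\C$. By Vinberg \cite{Vinberg}, $L_0$ lies in the trace field of the tensor square of $\iota$. By Procesi \cite{Procesi}, this trace field is generated by the numbers $(\tr\gamma)^2$ with $|\gamma|\leq C$. So $\sigma$ moves one of these numbers, and Remark \ref{Liouville} gives the gap.
\end{proof}

Put $V=F^{n+1}$. We give $V$ the Hermitian norm if $F=\C$ and the maximum norm otherwise. The group $\rho(\Gamma)$ preserves $\langle\cdot,\cdot\rangle$, and by Borel density it is Zariski dense in $\SO_{n+1}$. We now make its unboundedness and its irreducibility quantitative.

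\begin{lemma}\label{Large}
For every $x\geq1$ there is $\gamma\in\Gamma$ with $|\gamma|\leq E(x)$ and $\|\rho(\gamma)\|\geq x$.
\end{lemma}

\begin{proof}
Suppose that $\|\rho(\gamma)\|<x$ whenever $|\gamma|\leq j$. We bound $j$.

If $F$ is $p$-adic, consider the lattices $\sum_{|\gamma|\leq i}\rho(\gamma)\mathcal O_F^{n+1}$. They increase strictly with $i$, as $\rho$ is unbounded. For $i\leq j$ they lie in the ball of radius $x$. Hence $j\leq E(x)$.

If $F=\C$, put $T(A)=|S|^{-1}\sum_s\rho(s)^*A\rho(s)$ and $A_0=j^{-1}\sum_{0\leq i<j}T^i(I)$. Then $A_0\geq x^{-2}I$ and $\|TA_0-A_0\|\leq2x^2/j$. By Cramer's rule and Remark \ref{Liouville}, $A_0$ is within $Ex^2/j$ of a Hermitian matrix $A$ with $TA=A$. If $j\geq E(x)$, then $A$ is positive definite. The matrices $\rho(s)^*A\rho(s)$ have the same determinant as their mean $A$. Since $\log\det$ is strictly concave, they all equal $A$. So $\rho$ is bounded, a contradiction.
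\end{proof}

\begin{lemma}\label{Translates}
Let $W\subset V$ be a non-zero proper subspace and let $k\geq2$. There are $\gamma_1,\dots,\gamma_k$ of length at most $k$ such that, for $a\neq b$, some unit vector of $\rho(\gamma_a)W$ is at distance at least $1/E(k)$ from $\rho(\gamma_b)W$.
\end{lemma}

\begin{proof}
By Zariski density, every orbit in the Grassmannian over $\overline\Q$ is infinite. So every subspace has at least $k$ distinct translates by words of length at most $k$.

Let $x$ be the vector of Pl\"ucker coordinates. Choose $k$ such words, and for each pair $a<b$ choose a $2\times2$ minor of the pair of vectors $\gamma_ax,\gamma_bx$. The product of these minors is a homogeneous polynomial in $x$. As the choices vary, these polynomials and the Pl\"ucker quadrics have no common projective zero.

By Macaulay's bound \cite{Lazard}, their ideal contains all monomials of some degree at most $E(k)$. The coefficients in these identities are found by linear algebra, so Remark \ref{Liouville} bounds their images under $\sigma$. Evaluate at a unit Pl\"ucker vector of $W$. One of the products has absolute value at least $1/E(k)$, and hence so does each of its factors. Thus the corresponding translates are $1/E(k)$ apart in the Grassmannian.
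\end{proof}

\section{The Equidistribution of Large Hypersurfaces}\label{SecEqui}

Let $X=\Gamma\backslash G$, with invariant probability measure $m$. We use a Riemannian metric on $G$ which is left $G$-invariant and right $K$-invariant.

Let $P_0=\h^n\cap e_n^\perp$, let $H=\SO_0(n-1,1)$ be the subgroup fixing $e_n$, and put $K_H=K\cap H$. Let $a_t\in H$ translate along the geodesic in the span of $e_0,e_1$, towards its endpoint $\infty$. The unipotent elements fixing $\infty$ are written $u(z)$ with $z\in\R^{n-1}$, and those with $z_{n-1}=0$ lie in $H$. Put $u_s=u(s,0,\dots,0)$ and $\hat u_\tau=u(0,\dots,0,\tau)$.

Given finitely many geodesic hypersurfaces, let $Y\subset X$ be the set of $\Gamma g$ such that $gP_0$ is a lift of one of them. This is a finite union of compact $H$-orbits. Its volume is a constant multiple of the total volume of the hypersurfaces. Let $\mu$ be normalised volume on $Y$.

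\begin{theorem}\label{Equi}
If $\vol(Y)\geq E(1/\e)$, then $|\int f\,d\mu-\int f\,dm|\leq\e$ for every $1$-Lipschitz function $f:X\to[-1,1]$.
\end{theorem}

We need exponential mixing with explicit constants. The Poincar\'e inequality shows that the first non-zero Laplace eigenvalue of $M$ is at least $1/E$. Only the spherical complementary series accumulates at the trivial representation of $G$. The standard bounds on matrix coefficients (\cite[Section 2]{Shalom}, \cite[Section 2.4]{KM}) therefore give, after smoothing,
\begin{equation}\label{Mix}
\Big|\int f(xa_t)f'(x)\,dm-\int f\,dm\int f'\,dm\Big|\leq Ee^{-|t|/E}\|f\|_{\rm Lip}\|f'\|_{\rm Lip}.
\end{equation}

\begin{lemma}\label{Mixing}\leavevmode
\begin{enumerate}
\item Let $x$ have law $m$. Let $b,b'$ be independent, each with a bump function on the $\eta$-ball about $1\in G$ as its density. If $T\geq E(1/\eta)$, then the law of $(xb,xa_Tb')$ is at least $\frac12\,m\times m$.
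\item Let $f$ be as in Theorem \ref{Equi} and let $x\in X$. The average of $f(xu(z))$ over any cube of side at least $E(1/\e)$ is within $\e$ of $\int f\,dm$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density in (1) is, at each point, a correlation of two bump functions of integral one. So (1) follows from \eqref{Mix}.

Part (2) is Margulis's thickening argument \cite[Proposition 2.4.8]{KM}. Use $xu(e^tz)=xa_tu(z)a_{-t}$ to reduce to cubes smaller than the injectivity radius. Thicken these by a small neighbourhood in the opposite parabolic subgroup, which $a_{-t}$ does not expand. Then approximate by a Lipschitz function and apply \eqref{Mix}.
\end{proof}

Next we produce nearby pairs of points in $Y$. We use a Margulis function, as in \cite{EMM} and \cite{LM}.

\begin{lemma}\label{Contraction}
Let $2\leq j\leq n$, and let $c$ be a null coordinate on $\R^{j,1}$. Then $\int_{\SO(j)}|c(kr)|^{-1/3}dk\leq C|r|^{-1/3}$ for all $r\neq0$. Hence there is $T_0$, depending only on $n$, such that
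\[\int_{\SO(j)}|a_{\pm T_0}kr|^{-1/3}dk\leq\tfrac12|r|^{-1/3}\]
for all non-zero $r$ in a direct sum of at most $n$ copies of $\R^{j,1}$.
\end{lemma}

\begin{proof}
Write $r=(r_0,\vec r\,)$. Up to scale, $c(kr)=r_0+|\vec r\,|y$, where $y\in[-1,1]$ has density at most $C(1-y^2)^{-1/2}$. This gives the first bound. For the second, apply the first to the largest summand of $r$ and to the coordinate that $a_{\pm T_0}$ multiplies by $e^{T_0}$.
\end{proof}

The Lie algebra of $H$ has an $H$-invariant complement $\mathfrak r\cong\R^{n-1,1}$, to which we give a $K_H$-invariant norm. Write $r\in\mathfrak r$ as $(c,r',b)$ according to the weights $-1,0,1$ of $a_t$, so that $\exp(0,0,b)=\hat u_b$. In this section $N=\dim G$.

\begin{lemma}\label{Pairs}
Let $\eta\leq1/E$ and $\vol(Y)\geq\eta^{-N-2}$. There are random points $x$ and $x'=x\exp(r)$ of $Y$, with $r\in\mathfrak r$ and $|r|\leq\eta$, such that $x'$ has law $\mu$, the law of $x$ is at most $C\mu$, and $|c(r)|\geq\eta^{3N+7}$ with probability at least $1-E\eta^{1/3}$.
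\end{lemma}

\begin{proof}
Choose $\eta_0\geq1/E$ so that $(r,h)\mapsto x\exp(r)h$ is injective on balls of radius $10\eta_0$, for all $x$. For $x\in Y$, let $n_\eta(x)$ be the number of $r$ with $|r|\leq\eta$ and $x\exp(r)\in Y$. Distinct values of $r$ give disjoint pieces of $H$-orbits, so $n_{\eta_0}\leq E\vol(Y)$.

Cover $X$ by $E\eta^{-N}$ sets of diameter $\eta/C$, and discard those of $\mu$-measure less than $\eta^{N+1}$. Each remaining set meets $Y$ in at most $n_\eta(x)$ pieces of volume at most $1$, where $x$ is any of its points in $Y$. So
\begin{equation}\label{Many}
n_\eta\geq\eta^{N+1}\vol(Y)\quad\text{outside a set of $\mu$-measure }E\eta.
\end{equation}

Let $\omega$ be the measure on pairs $(x,r)$ with $r\neq0$ and $x,x\exp(r)\in Y$ which is $\mu$ in $x$ and counting measure in $r$. It is invariant under $(x,r)\mapsto(xh,\Ad(h^{-1})r)$ for $h\in H$. It is also invariant under $(x,r)\mapsto(x\exp r,-r)$, because this map is $H$-equivariant.

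Put $\eta_1=e^{-T_0}\eta_0$ and $I=\int_{|r|\leq\eta_1}|r|^{-1/3}d\omega$. This is finite, since $Y$ is a compact submanifold transverse to $\mathfrak r$. Average over $h=ka_{T_0}$ with $k\in K_H$. Lemma \ref{Contraction} gives
\[I\leq\tfrac12I+\tfrac12\eta_1^{-1/3}\,\omega(|r|\leq\eta_0),\]
so $I\leq E\vol(Y)$. Thus for $\eta'\leq\eta_1$ we have
\begin{equation}\label{Few}
\int n_{\eta'}\,d\mu\leq1+E(\eta')^{1/3}\vol(Y).
\end{equation}

Now choose $x'$ with law $\mu$, and choose $x=x'\exp(-r)$ uniformly among the $n_\eta(x')$ possibilities. By the symmetry of $\omega$, the density of $x$ is $\sum_r1/n_\eta(x\exp r)$, summed over the $r$ counted by $n_\eta(x)$. Partition the $\eta$-ball of $\mathfrak r$ into $C$ sets of diameter $\eta/2$. If $r,r^*$ lie in the same set, then $\exp(-r)\exp(r^*)=\exp(r^{**})h$ with $|r^{**}|\leq\eta$ and $h\in H$ small, and $r^{**}$ determines $r^*$. So each set contributes at most $1$ to the sum, and the density is at most $C$.

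By \eqref{Many} and \eqref{Few}, the probability that $|r|\leq\eta^{3N+6}$ is at most $E\eta$. The law of $r$ is $K_H$-invariant, so by Lemma \ref{Contraction} the probability that $|c(r)|<\eta|r|$ is at most $C\eta^{1/3}$.
\end{proof}

We can now run the polynomial divergence argument of Margulis and Ratner. In \cite{EMV} this is made effective by a spectral gap on $Y$. We have no such gap, so we use pigeonholing to find a range of scales on which ergodic averages barely move, in the spirit of \cite{AGT}.

\begin{proof}[Proof of Theorem \ref{Equi}]
It suffices to obtain the error $C\e$. Let $s_0=E(1/\e)$ be a large side length for which Lemma \ref{Mixing}(2) holds. Let $\bar f(x)$ be the average of $f(xu(z,0))$ over $z\in[0,s_0]^{n-2}$. This function is $E(s_0)$-Lipschitz and has the same $\mu$-integral as $f$. Put $f_\tau(x)=\bar f(x\hat u_\tau)$, which is $C$-Lipschitz in $\tau$. Let $\mathcal T=\e\Z\cap[-s_0-1,s_0+1]$.

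\emph{Choosing the scale.} Consider the spectral measures of the functions $f_\tau$, $\tau\in\mathcal T$, for the action of $u_s$ on $L^2(\mu)$. Take $\eta_1\leq1/E(1/\e)$ and $\eta_{j+1}=\eta_j^{8(2N+1)}$. The frequency bands $\eta_j^{2N+1}<|\zeta|\leq\eta_j^{1/8}$ are disjoint. So for some $j\leq J$ the band of $\eta=\eta_j$ has total spectral mass at most $|\mathcal T|/J$. Put $\ell=\eta^{-1/4}$ and
\[F_\tau(x)=\frac1\ell\int_0^\ell f_\tau(xu_s)\,ds,\qquad
\mathcal M(x)=\sum_{\tau\in\mathcal T}\ \sup_{0<T\leq\eta^{-2N}}\frac1T\int_0^T|F_\tau(xu_s)-F_\tau(x)|\,ds.\]

Split $F_\tau$ into its part with frequencies at most $\eta^{2N+1}$ and a remainder. The first part has $u_s$-derivative of $L^2$-norm at most $\eta^{2N+1}$, so its contribution to the supremum has norm at most $\eta$. Averaging over $[0,\ell]$ multiplies frequency $\zeta$ by at most $2/(\ell|\zeta|)$. So the remainder has norm at most $(|\mathcal T|/J)^{1/2}+2\eta^{1/8}$. By the maximal ergodic theorem,
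\[\|\mathcal M\|_2\leq C|\mathcal T|\big((|\mathcal T|/J)^{1/2}+\eta^{1/8}\big)\leq\e^3\]
for suitable $J$ and $1/\eta_1$, both at most $E(1/\e)$. Note that $1/\eta\leq E(1/\e)$ too. We may therefore apply Lemma \ref{Pairs}. With probability at least $1-C\e$ we have $\mathcal M(x),\mathcal M(x')\leq\e^2$ and $|c(r)|\geq\eta^{3N+7}$. Assume that these hold.

\emph{Divergence.} We have $x'u_s=xu_s\exp(\Ad(u_{-s})r)$. The first coordinate of $\Ad(u_{-s})r$ is $c$, and its middle part has size at most $C(\eta+|cs|)$. Its last coordinate is a quadratic polynomial $b(s)$. The coefficients of $b$ are at most $C\eta$, and the leading one is a fixed non-zero multiple of $c$.

Let $T>0$ be the first time at which $|b(T)|=s_0$. Then $|c|\leq Cs_0/T^2$, and $|b'|\leq Cs_0/T$ on $[0,2T]$. It follows that $\eta^{-1/2}\leq T\leq\eta^{-2N}$. For $s\in[0,T]$ and $s'\in[0,\ell]$, the point $x'u_{s+s'}$ is thus within $E(s_0)\eta^{1/4}$ of $xu_{s+s'}\hat u_{b(s)}$. Hence
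\[|F_0(x'u_s)-F_{b(s)}(xu_s)|\leq\e.\]

The bounds on $\mathcal M$ now give $|F_0(x')-F_{b(s)}(x)|\leq C\e$ for all $s\in[0,T]$ outside a set of measure $2\e T$. The image of this set under $b$ has measure at most $C\e s_0$, while $b([0,T])$ contains $[C\eta,s_0]$ or $[-s_0,-C\eta]$. So $F_0(x')$ is within $C\e$ of the average of $F_\tau(x)$ over $[0,s_0]$ or over $[-s_0,0]$. By Lemma \ref{Mixing}(2), that average is within $\e$ of $\int f\,dm$. Since $x'$ has law $\mu$ and $\int F_0\,d\mu=\int f\,d\mu$, the theorem follows.
\end{proof}

\section{A Boundary Map with Effective Estimates}\label{SecBoundary}

\begin{defn}[Norms Along $\h^n$]
For $p\in\gamma\D$ put $\|v\|_p=\|\rho(\gamma)^{-1}v\|$. Write $d_p(v,W)$ for the $\|\cdot\|_p$-distance from $v$ to a subspace $W$, divided by $\|v\|_p$.
\end{defn}

These norms are $\Gamma$-equivariant, and each is its own dual under $\langle\cdot,\cdot\rangle$. In particular, $|\langle v,w\rangle|\leq\|v\|_p\|w\|_p$.

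For any $p,q$ there is a basis which is orthonormal at $p$ and orthogonal at $q$. This is the singular value decomposition, or the Smith normal form in the $p$-adic case. Denote the $q$-norms of the basis vectors by $\lambda_1(p,q)\geq\dots\geq\lambda_{n+1}(p,q)$. Self-duality gives $\lambda_{n+2-i}=1/\lambda_i$, so $\lambda_2\geq1$. Also
\[\lambda_1(p,q)=\lambda_1(q,p)\leq E^{1+d(p,q)}.\]

By Furstenberg's lemma \cite[Proposition 4.3.9]{Zimmer}, there is a measurable $\Gamma$-equivariant map $\xi\mapsto\nu_\xi$ from $\partial\h^n$ to the probability measures on $\PP(V)$. Let $\vartheta_p$ be the visual measure from $p$, and put $\nu_p=\int\nu_\xi\,d\vartheta_p(\xi)$. For each Borel set $\Omega$, the function $p\mapsto\nu_p(\Omega)$ is harmonic.

We write $\phi(\xi)$ for a random line with law $\nu_\xi$. Different samples are independent once the boundary points are given. The three lemmas below are quantitative forms of arguments of Furstenberg \cite{Furstenberg} and of Guivarc'h and Raugi \cite{GR}.

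\begin{lemma}\label{Spread}
For every $\e>0$ there is $\delta\geq1/E(1/\e)$ such that $\nu_p\{v:d_p(v,W)\leq\delta\}\leq\e$ for all $p$ and all proper subspaces $W$.
\end{lemma}

\begin{proof}
Let $m_j(\delta)$ be the supremum of this measure over all $p$ and all $W$ of dimension $j$. We induct on $j$, starting from $m_0(1/2)=0$. Put $k=\lceil3/\e\rceil$, and choose $\delta_0$ with $m_{j-1}(\delta_0)\leq\e/(3k)$.

Choose $r=E(k)$ so that words of length at most $k$ move points of $\D$ by at most $r$. Choose $\Lambda=E(k)$ so that $d_{p'}\leq\Lambda d_p$ whenever $d(p,p')\leq r+1$. Let $\tau=1/E(k)$ be small. By pigeonholing on a geometric progression of ratio $\Lambda$, we can find $\delta$ with
\[m_j(\Lambda\delta)\leq m_j(\delta)+\tau,\]
where $\delta\geq1/E(k,1/\delta_0)$ and $\delta/\delta_0$ is as small as is needed below.

Choose $p\in\D$ and $W$ so that $\Omega=\{d_p(\cdot,W)\leq\delta\}$ has $\nu_p(\Omega)\geq m_j(\delta)-\tau$. On the ball of radius $r+1$ about $p$, the harmonic function $p'\mapsto m_j(\Lambda\delta)-\nu_{p'}(\Omega)$ is non-negative. At $p$ it is at most $2\tau$. By Harnack's inequality it is at most $\e/3$ on the ball of radius $r$. So the elements $\gamma_a$ of Lemma \ref{Translates} satisfy
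\[\nu_p(\rho(\gamma_a)\Omega)=\nu_{\gamma_a^{-1}p}(\Omega)\geq m_j(\delta)-\e/3.\]

For $a\neq b$, there is a functional of norm one which vanishes on $\rho(\gamma_b)W$ and has norm at least $1/E(k)$ on $\rho(\gamma_a)W$. Its kernel in $\rho(\gamma_a)W$ has dimension $j-1$. The set $\rho(\gamma_a)\Omega\cap\rho(\gamma_b)\Omega$ lies within $E(k)\delta\leq\delta_0$ of this kernel. Inclusion--exclusion gives
\[1\geq k\big(m_j(\delta)-\e/3\big)-k^2m_{j-1}(\delta_0),\]
so $m_j(\delta)\leq\e$. The induction has only $n$ steps, so the final bound has the required form.
\end{proof}

To keep track of errors we use stochastic order notation, with a parameter $R$ which will be introduced in Section \ref{SecHyperplanes}.

\begin{defn}[Orders of Magnitude]
We write $Z=O_P(1)$ if, for every $\e>0$, we have $|Z|\leq E(1/\e)$ with probability at least $1-\e$ whenever $R\geq E(1/\e)$. We write $Z=o_P(1)$ if instead $|Z|\leq\e$ with that probability. For non-random $Z$ we write $o(1)$. Unless we say otherwise, these bounds are uniform in all other parameters. In the present section nothing depends on $R$.

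Lines are represented by unit vectors. Two lines are \emph{close}, written $\approx$, if their distance is $o_P(1)$. They are \emph{separated} if the reciprocal of their distance is $O_P(1)$. Lines $v_1,\dots,v_j$ are \emph{well spread} if $\|v_1\wedge\dots\wedge v_j\|^{-1}=O_P(1)$.
\end{defn}

The usual rules apply. For example, $O_P(1)\cdot o_P(1)=o_P(1)$. By Lemma \ref{Spread}, up to $n+1$ independent samples from $\nu_p$ are well spread at $p$.

A \emph{random frame} is an element $g$ chosen by Haar measure from $\{g:go\in\D\}$. Norms are taken at $go$ unless another point is named. For fixed $b\in G$, replacing $g$ by $gb$ does not change the law of any $\Gamma$-invariant quantity.

\begin{lemma}\label{Shrink}
Let $\xi$ have law $\vartheta_p$, and let $q$ be the point at distance $r$ on the ray from $p$ to $\xi$. Then, uniformly in $p$ and $r$,
\[\|\phi(\xi)\|_q=O_P(1)\,\|\phi(\xi)\|_p/\lambda_1(p,q).\]
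\end{lemma}

\begin{proof}
For each tile $\gamma\D$, choose $y$ with $\|y\|_{\gamma o}=1$ and $\|y\|_p=1/\lambda_1(p,\gamma o)$. If $q\in\gamma\D$, then $|\langle y,\phi(\xi)\rangle|\leq\|\phi(\xi)\|_p/\lambda_1(p,q)$. So it suffices to show that $|\langle y,\phi(\xi)\rangle|\geq\delta\|\phi(\xi)\|_q$ with high probability.

On the set of $\xi$ for which $q\in\gamma\D$, the Poisson kernel gives $\vartheta_p\leq Ee^{-(n-1)r}\vartheta_{\gamma o}$. At most $Ee^{(n-1)r}$ tiles meet the sphere of radius $r$. Summing over them, the probability of failure is at most $E$ times the largest of the numbers $\nu_{\gamma o}\{d_{\gamma o}(\cdot,y^\perp)\leq\delta\}$. Now apply Lemma \ref{Spread}.
\end{proof}

\begin{lemma}\label{Grow}
Let $g$ be a random frame and let $x\geq1$. If $r\geq E(x,1/\e)$, then $\lambda_1(go,ga_ro)>x$ with probability at least $1-\e$.
\end{lemma}

\begin{proof}
Put $p=go$. Let $\delta$ be given by Lemma \ref{Spread} for the value $1/4$. Choose a $\delta/(4x^2)$-dense set $\mathcal Y$ of at most $E(x)$ unit vectors, and put $\Omega_y=\{d_p(\cdot,y^\perp)\leq\delta/(2x^2)\}$ for $y\in\mathcal Y$.

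Suppose that $\lambda_1(p,p')\leq x$ and $\lambda:=\lambda_1(p',p'')\geq2x^2/\delta$. Then $\nu_{p'}(\Omega_y)\leq1/4$ for all $y$. On the other hand, as in the previous proof, a set of $\nu_{p''}$-measure $3/4$ satisfies $\|v\|_{p''}\leq\|v\|_{p'}/(\delta\lambda)$. Choose $y'$ with $\|y'\|_{p'}=1$ and $\|y'\|_{p''}=1/\lambda$. These $v$ satisfy $d_{p'}(v,y'^\perp)\leq1/(\delta\lambda^2)$, and hence $d_p(v,y'^\perp)\leq\delta/(4x^2)$. So $\nu_{p''}(\Omega_y)\geq3/4$ for some $y\in\mathcal Y$.

Take a random walk $p_0=p,p_1,\dots$ whose steps are uniform in balls of radius $E(x)$. By Lemma \ref{Large}, we may choose this radius so that each step has $\lambda_1(p_j,p_{j+1})\geq2x^2/\delta$ with conditional probability at least $1/E(x)$. Each $\nu_{p_j}(\Omega_y)$ is a martingale in $[0,1]$, so the expected sum of its squared increments is at most $1$. By the previous paragraph,
\[\sum_j\mathrm{Prob}\big(\lambda_1(p,p_j)\leq x\big)\leq E(x).\]
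The law of $p_j$ is a mixture of uniform measures on spheres about $p$. So the conclusion holds for some radius $r_0\leq E(x,1/\e)$.

For $r\geq r_0$, apply Lemma \ref{Shrink} to the segments $[0,r_0]$ and $[r_0,r]$ of the geodesic. This gives
\[\frac1{\lambda_1(go,ga_ro)}\leq\frac{\|\phi(g\infty)\|_{ga_ro}}{\|\phi(g\infty)\|_{go}}=\frac{O_P(1)}{\lambda_1(go,ga_{r_0}o)}.\]
Choosing $r_0$ for a suitably larger value of $x$ completes the proof.
\end{proof}

\section{Sending Hyperplanes to Hyperplanes}\label{SecHyperplanes}

Let $R$ be large, and suppose that $M$ contains finitely many geodesic hypersurfaces with $\vol(Y)\geq E(R)$. Our aim is to reach a contradiction once $R\geq E$.

Let $P$ be a lift of one of these hypersurfaces, and let $\Delta$ be the group of elements of $\Gamma$ preserving $P$ and each of its sides. By Borel density, the fixed space of $\iota(\Delta)$ is a line. It is cut out by linear equations over $L$. Applying $\sigma$ gives a line $s(P)\subset V$, and $s(\gamma P)=\rho(\gamma)s(P)$.

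By Theorem \ref{Equi} and Kantorovich duality, we can couple a random frame $g$ with an element $g'$ such that $\Gamma g'$ has law $\mu$, and $d(g,g')\leq e^{-2R}$ with probability at least $1-1/R$.

\begin{defn}[The Conjugate Normal]
Let $\Psi(g)$ be the random line $s(g'P_0)$. We extend the conditional law of $g'$ given $g$ equivariantly to almost every $g\in G$. As with $\phi$, different samples are conditionally independent.
\end{defn}

We shall need to apply the results of Section \ref{SecBoundary} to boundary points which are not independent.

\begin{remark}\label{Generic}
Let $(t_1,\dots,t_j)$ be a random configuration in $\partial\h^n$, where each $t_i$ is independent and uniform on some round subsphere of positive dimension. Call it \emph{generic} if the $G$-translates of such configurations fill a set with interior in $(\partial\h^n)^j$.

Let $b$ be uniform in $\{b\in G:d(o,bo)\leq1\}$. For a generic configuration, the algebraic map $(b,t)\mapsto(bt_1,\dots,bt_j)$ is a submersion almost everywhere. By the coarea formula and the \L ojasiewicz inequality, the preimage of a set of measure $\e$ has measure at most $C\e^{1/C}$. The constants are uniform over compact algebraic families of generic configurations.

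So an $O_P(1)$ bound for independent uniform points also holds for $(bt_1,\dots,bt_j)$. Replacing $g$ by $gb$, we see in particular that $\phi(gt_1),\dots,\phi(gt_j)$ are well spread when $j\leq n+1$. The basic example is that $n$ points of $\partial P_0$ are generic, since any $n$ boundary points lie on a hyperplane.
\end{remark}

\begin{lemma}\label{Recover}
Let $\xi_1,\dots,\xi_n$ be independent with law $\vartheta_p$, and let $q_j$ be at distance $r$ on the ray from $p$ to $\xi_j$. Then, simultaneously for all $v\in V$,
\begin{equation}\label{Star}
\|v\|_p\leq O_P(1)\Big(\frac{\|v\|_{q_1}}{\lambda_2(p,q_1)}+\sum_{j=2}^n\frac{\|v\|_{q_j}}{\lambda_1(p,q_j)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take the basis adapted to $p$ and $q_1$. Its first two coordinate functionals are at most $\|v\|_{q_1}/\lambda_2(p,q_1)$ on $v$. Represent them by unit vectors $y_1,y_2$. The unit vectors $\phi(\xi_2),\dots,\phi(\xi_n)$ are independent of these, so by Lemma \ref{Spread} all $n+1$ vectors together are well spread. Hence $\|v\|_p$ is at most $O_P(1)$ times the largest pairing of $v$ with one of them. Finally, $|\langle v,\phi(\xi_j)\rangle|\leq\|v\|_{q_j}\|\phi(\xi_j)\|_{q_j}$, and Lemma \ref{Shrink} bounds the last factor.
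\end{proof}

The second singular value appears in \eqref{Star} because a hyperplane supplies only $n$ generic points, while $V$ has dimension $n+1$. This will force $\rho$ to contract in a single direction, even though its target may have higher rank.

\begin{defn}[Continuity in Probability]
A random quantity $Z(g)$ is \emph{continuous in probability} if for each $\e>0$ there is $\eta\geq1/E(1/\e)$ with the following property. Whenever $d(b,1)\leq\eta$ and $R\geq E(1/\e)$, the values $Z(g)$ and $Z(gb)$ are within $\e$ of each other with probability at least $1-\e$.
\end{defn}

Taking $b=1$ shows that two samples of such a quantity at the same point are close.

\begin{theorem}\label{Orthogonal}
Let $g$ be a random frame.
\begin{enumerate}
\item If $t$ is uniform on $\partial P_0$, then $\langle\Psi(g),\phi(gt)\rangle=o_P(1)$.
\item The line $\phi(gt)$ is continuous in probability, uniformly in $t\in\partial\h^n$.
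\end{enumerate}
\end{theorem}

\begin{proof}
Let $g_0$ be a random frame, let $b$ be as in Remark \ref{Generic}, and put $g=g_0b$ and $p=g_0o$. Choose $k_1,\dots,k_n$ independently and uniformly from $K_H$. Put $\xi_j=gk_j\infty$, and for $r\leq R$ define $q_j$ as in Lemma \ref{Recover}. Given $g_0$, each $\xi_j$ has law $\vartheta_p$. By Remark \ref{Generic}, the inequality \eqref{Star} holds for these points.

Let $v$ span $\Psi(g)=s(g'P_0)$, and put
\[J_j=\|v\|_{g'k_ja_ro}\big/\|v\|_{g'o}.\]
With probability at least $1-1/R$, the points $g'o$ and $g'k_ja_ro$ are within distance $2$ of $p$ and $q_j$ respectively. Then $J_j$ agrees with $\|v\|_{q_j}/\|v\|_p$ up to a factor $E$. So \eqref{Star} gives
\begin{equation}\label{StarJ}
1\leq O_P(1)\Big(\frac{J_1}{\lambda_2(p,q_1)}+\sum_{j=2}^n\frac{J_j}{\lambda_1(p,q_j)}\Big).
\end{equation}

All the denominators are at least $1$, so $1/\max_jJ_j=O_P(1)$. Given $g'$, the $J_j$ are independent and identically distributed. By Jensen's inequality,
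\[\mathrm{Prob}(J_1<\delta)^n\leq\mathrm{Prob}(\max\nolimits_jJ_j<\delta).\]
Hence $1/J_j=O_P(1)$.

Now we use that the hypersurfaces are closed. Let $w\in K_H$ reverse $a_t$. Right multiplication by $a_rw$ preserves $\mu$ and the hyperplane, and it exchanges the two ends of the segment of length $r$. So $J_j$ and $1/J_j$ have the same law. Thus $J_j=O_P(1)$, uniformly for $r\leq R$.

Take $r=R$. By Lemmas \ref{Shrink} and \ref{Grow}, unit representatives at $p$ satisfy
\[|\langle v,\phi(\xi_1)\rangle|\leq\|v\|_{q_1}\|\phi(\xi_1)\|_{q_1}=O_P(1)/\lambda_1(p,q_1)=o_P(1).\]
This proves (1).

For (2), return to \eqref{StarJ} with $J_j=O_P(1)$. By Lemma \ref{Grow}, the terms with $j\geq2$ are negligible once $r$ is large. So $\lambda_2(p,q_1)\leq E(1/\e)$ with probability at least $1-\e$, whenever $E(1/\e)\leq r\leq R$. Applying Lemma \ref{Grow} again, we can make $\lambda_2/\lambda_1\leq\e$ with probability at least $1-\e$ for some $r\leq E(1/\e)$.

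Let $g$ now be a random frame, put $q=ga_ro$, and let $d(b,1)\leq e^{-2r}$. Apply Lemma \ref{Shrink} to $g$ and to $gb$. It shows that both $\phi(g\infty)$ and $\phi(gb\infty)$ have $q$-norm $O_P(1)/\lambda_1(go,q)$. Since $\lambda_n=1/\lambda_2$, a unit vector $y$ lies within $\lambda_2\|y\|_q$ of the last line of the adapted basis. So the two lines are within $O_P(1)\lambda_2/\lambda_1$ of each other. This proves (2) for $t=\infty$. The general case follows on replacing $g$ by $gk$ with $k\in K$.
\end{proof}

\begin{corollary}\label{Normal}
Let $g$ be a random frame.
\begin{enumerate}
\item If $h\in G$ preserves $P_0$, then $\Psi(gh)\approx\Psi(g)$. Here the threshold for $R$ is $E(1/\e,d(o,ho))$.
\item $\Psi$ is continuous in probability.
\item $\langle\Psi(g),\phi(gt)\rangle=o_P(1)$ for every fixed $t\in\partial P_0$, uniformly in $t$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $t_1,\dots,t_n$ be independent and uniform on $\partial P_0$. The lines $\phi(gt_j)$ are well spread. So any unit vector $y$ lies within $O_P(1)\max_j|\langle y,\phi(gt_j)\rangle|$ of their common orthogonal line. By Theorem \ref{Orthogonal}(1), this line is close to $\Psi(g)$.

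For (1), take $y=\Psi(gh)$. The map $h$ distorts the uniform measure on $\partial P_0$, and the norms, by a factor at most $E(d(o,ho))$. So Theorem \ref{Orthogonal}(1), applied to $gh$, bounds the pairings. For (2), take $y=\Psi(gb)$ and use both parts of Theorem \ref{Orthogonal}.

For (3), let $k$ be uniform in $K_H$, so that $kt$ is uniform. By (1) and Theorem \ref{Orthogonal}(1), we have $\langle\Psi(gk),\phi(gkt)\rangle=o_P(1)$. Finally, $gk$ is a random frame.
\end{proof}

\section{Pencils of Hyperplanes}\label{SecPencils}

Let $m_\theta\in K$ be the rotation of the span of $e_{n-1},e_n$ through the angle $\theta$. It commutes with $a_t$. The hyperplanes $m_\theta P_0$, for $\theta\in\R/\pi\Z$, form a pencil about a subspace $\Sigma$ of codimension two.

\begin{lemma}\label{Pencil}
For $\theta\in[\pi/4,3\pi/4]$, the lines $\Psi(g)$ and $\Psi(gm_\theta)$ are separated. For every $\theta$, the line $\Psi(gm_\theta)$ is within $o_P(1)$ of the plane $\Pi$ spanned by $\Psi(g)$ and $\Psi(gm_{\pi/2})$.
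\end{lemma}

\begin{proof}
The configuration of $n$ points on $\partial P_0$ and one point on $m_\theta\partial P_0$ is generic. Indeed, through a boundary point off a given hyperplane there is a hyperplane meeting the given one at angle $\theta$. So the $n+1$ values of $\phi$ are well spread. By Corollary \ref{Normal}(3), each pairs with $\Psi(g)$ to at most $o_P(1)$ plus the distance from $\Psi(g)$ to $\Psi(gm_\theta)$. This proves the first claim.

Likewise, $n-1$ points on $\partial\Sigma$ are generic, so their values under $\phi$ are well spread. By Corollary \ref{Normal}(3), every $\Psi(gm_\theta)$ is within $o_P(1)$ of the plane orthogonal to these values. By the first claim, that plane is within $o_P(1)$ of $\Pi$.
\end{proof}

\begin{defn}[The Coordinate on a Pencil]
Replace each $\Psi(gm_\theta)$ by a nearest line in $\Pi$. Let $\alpha(g,\theta)\in\PP^1(F)$ be its value in the projective coordinate which takes the values $0,1,\infty$ at $\theta=0,\pi/4,\pi/2$. We use the chordal metric on $\PP^1(F)$.
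\end{defn}

Thus $\alpha(g,\theta)$ is the cross ratio of four nearly coplanar lines, three of which are separated. Such a cross ratio changes by at most $O_P(1)$ times the displacement of the lines. Up to $o_P(1)$, it does not depend on the choice of nearby plane or on a bounded change of norm.

\begin{lemma}\label{Constant}
There is a non-random function $\alpha:\R/\pi\Z\to\PP^1(F)$ with $\alpha(g,\theta)\approx\alpha(\theta)$. Moreover, $\alpha(\theta)$ and $\alpha(\theta')$ are within $\e$ of each other when $|\theta-\theta'|\leq1/E(1/\e)$ and $R\geq E(1/\e)$.
\end{lemma}

\begin{proof}
The law of $\alpha(g,\theta)$ given $g$ depends only on $\Gamma g$. By Corollary \ref{Normal}(2), it is continuous in probability, uniformly in $\theta$.

Given $\e$, choose the corresponding $\eta$, and then choose $T$ as in Lemma \ref{Mixing}(1). Since $a_T$ commutes with $m_\theta$ and preserves $P_0$, Corollary \ref{Normal}(1) applies to all four lines. So for $R\geq E(T,1/\e)$, the values $\alpha(ga_T,\theta)$ and $\alpha(g,\theta)$ are within $\e$ of each other with probability at least $1-\e$.

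It follows that $\alpha(gb,\theta)$ and $\alpha(ga_Tb',\theta)$ are within $3\e$ with probability at least $1-3\e$. By Lemma \ref{Mixing}(1), the values at two independent random frames are within $3\e$ with probability at least $1-6\e$. Hence $\alpha(g,\theta)$ is close to a constant. Continuity in $\theta$ follows from Corollary \ref{Normal}(2).
\end{proof}

We may take $\alpha$ to equal $0,1,\infty$ at $0,\pi/4,\pi/2$.

\begin{lemma}\label{Tangent}
If $R\geq E$, then $F=\C$. In this case $\alpha(\theta)$ is within $o(1)$ of $\tan\theta$.
\end{lemma}

\begin{proof}
Suppose that $F$ is $p$-adic, so that the chordal metric is an ultrametric. Join $0$ to $\pi/2$ by small steps and apply Lemma \ref{Constant} with $\e=1/2$. This puts $\alpha(0)=0$ within $1/2$ of $\alpha(\pi/2)=\infty$, which is false. So $F=\C$.

By Lemma \ref{Pencil}, the points $\alpha(\theta)$ and $\alpha(\theta')$ are at least $1/E$ apart when $\theta-\theta'\in[\pi/4,3\pi/4]$. Let $A_\beta$ be the M\"obius map sending $0,1,\infty$ to $\alpha(\beta),\alpha(\beta+\pi/4),\alpha(\beta+\pi/2)$. It and its inverse are $E$-Lipschitz. Comparing the frames $g$ and $gm_\beta$ gives
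\[\alpha(\theta+\beta)\approx A_\beta\,\alpha(\theta),\qquad\text{and hence}\qquad A_{\beta+\beta'}\approx A_\beta A_{\beta'}.\]

The element $w\in K$ which negates $e_2$ and $e_n$ preserves $P_0$ and inverts $m_\theta$. Comparing $g$ and $gw$ gives $\alpha(-\theta)\approx a\,\alpha(\theta)$, where $a=\alpha(-\pi/4)$. Taking $\theta=-\pi/4$ shows that $a^2\approx1$. As $a$ is separated from $\alpha(\pi/4)=1$, we get $a\approx-1$. So $A_{\pi/2}$ is within $o(1)$ of $z\mapsto-1/z$.

Each $A_\beta$ nearly commutes with this map, so it nearly permutes its fixed points $\pm i$. Since $A_\beta\approx A_{\beta/2}^2$, it nearly fixes both. In the coordinate $(1+iz)/(1-iz)$, it is therefore close to multiplication by
\[f(\beta)=\frac{1+i\alpha(\beta)}{1-i\alpha(\beta)}.\]
So $1/E\leq|f|\leq E$ and $f(\beta+\beta')=f(\beta)f(\beta')(1+o(1))$.

The logarithm of the last factor is a uniformly small cocycle on $\R/\pi\Z$. Averaging it with an invariant mean, as in \cite{Kazhdan}, gives a homomorphism $\chi:\R/\pi\Z\to\C^\times$ with $f=\chi\cdot(1+o(1))$. By Lemma \ref{Constant}, $\chi$ is within $1/2$ of $1$ on a neighbourhood of $0$. Hence it is continuous, and $\chi(\theta)=e^{2ij\theta}$ for some integer $j$.

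If $|j|\neq1$, then $\chi(\theta)=1$ for some $\theta\in[\pi/3,\pi/2]$. This contradicts the separation of $\alpha(\theta)$ from $\alpha(0)$. Finally $f(\pi/4)=i$, so $j=1$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose, as above, that some finite collection of geodesic hypersurfaces has $\vol(Y)\geq E(R)$, where $R\geq E$. By Lemma \ref{Tangent}, $F=\C$. We regard points of $\partial\h^n$ as lines in $\R^{n+1}\subset V$.

Given $n+3$ lines in general position, the first $n-1$ span a hyperplane of $V$ with each of the last four. These four hyperplanes lie in a pencil. Call their cross ratio the \emph{pencil ratio} of the lines.

Let $t_1,\dots,t_{n+3}$ be independent and uniform on $\partial\h^n$. Choose $b\in G$ such that $b\,\partial\Sigma$ contains $t_1,\dots,t_{n-1}$, with $d(o,bo)$ minimal. Choose $\theta_1,\dots,\theta_4$ with $t_{n-1+j}\in bm_{\theta_j}\partial P_0$. Then $d(o,bo)=O_P(1)$ and the angles are separated. The pencil ratio of the $t_i$ is the cross ratio of the numbers $\tan\theta_j$.

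Any $n+1$ of the lines $\phi(gt_i)$ are well spread. Condition on the $t_i$ and apply Corollary \ref{Normal}(3). It shows that $\Psi(gbm_{\theta_j})$ is close to the line orthogonal to $\phi(gt_1),\dots,\phi(gt_{n-1})$ and $\phi(gt_{n-1+j})$. By Lemmas \ref{Constant} and \ref{Tangent}, applied to the frame $gb$, the pencil ratios of the $t_i$ and of the $\phi(gt_i)$ therefore differ by $o_P(1)$.

Let $A$ be the projective map sending $t_i$ to $\phi(gt_i)$ for $i\leq n+2$. Both $A$ and $A^{-1}$ are $O_P(1)$-Lipschitz. The ratios of the homogeneous coordinates of a point, relative to a projective frame, are pencil ratios. Hence
\[At\approx\phi(gt)\]
for a further independent uniform point $t$.

Take $\gamma_0$ from Lemma \ref{Place} and put $\gamma'=g^{-1}\gamma_0g$. Given $g$, the point $\gamma't$ has density at most $E$. Also $\rho(\gamma_0)\phi(gt)$ is a sample of $\phi(g\gamma't)$. So
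\[A\gamma't\approx\rho(\gamma_0)\phi(gt)\approx\rho(\gamma_0)At.\]
Applying this to $n+2$ independent points $t$ shows that $A\gamma'A^{-1}$ and $\rho(\gamma_0)$ are within $o_P(1)$ of each other in $\mathrm{PGL}_{n+1}(\C)$.

The function $\tr(x)\tr(x^{-1})$ is well defined on this group, and it equals $(\tr x)^2$ on orthogonal matrices. Thus
\[(\tr\rho(\gamma_0))^2-(\tr\gamma_0)^2=o(1).\]
For some $R\leq E$ this contradicts Lemma \ref{Place}. So every finite collection of geodesic hypersurfaces has total volume at most $E$, and the theorem follows.
\end{proof}

\section{Finding the Maximal Submanifolds}\label{SecAlgorithm}

We now allow any codimension. It is easy to list geodesic submanifolds one at a time, and the difficulty is to know when to stop. We give a certificate that a list is complete.

Let $H_2=\SO_0(2,1)\subset G$ preserve the plane $P_2$ through $o$. For a geodesic submanifold $Z$, let $\hat Z\subset X$ be the set of $\Gamma g$ such that $gP_2$ lies in a lift of $Z$. Let $V'$ be the space of traceless self-adjoint endomorphisms of $V$. This is a faithful irreducible representation of the adjoint group of $\SO_{n+1}$. The group $H_2$ acts on the right of the compact space
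\[\mathcal B=\Gamma\backslash\big(G\times\PP(V')\big).\]

\begin{theorem}[Ratner \cite{Ratner}; Bader, Fisher, Miller and Stover \cite{BFMS}]\label{Known}\leavevmode
\begin{enumerate}
\item $M$ has finitely many maximal geodesic submanifolds.
\item Every ergodic $H_2$-invariant probability measure on $X$, other than $m$, is supported on some $\hat Z$.
\item No $H_2$-invariant probability measure on $\mathcal B$ projects to $m$.
\end{enumerate}
\end{theorem}

Part (1) is Theorem 1.1 of \cite{BFMS}. Part (2) is Ratner's theorem, together with the description of the subgroups containing $H_2$ in Section 3 of \cite{BFMS}. For part (3), Theorem 1.6 of \cite{BFMS} says that such a measure would make $\rho$, taken in the adjoint group, extend continuously to $G$. Its compatibility hypothesis is verified for these targets in Section 3 of that paper. In the $p$-adic case the extension would be trivial, and over $\C$ it would preserve adjoint traces. Both conclusions contradict Lemma \ref{Place}.

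\begin{lemma}\label{Lift}
Each geodesic submanifold $Z$ gives an $H_2$-invariant probability measure on $\mathcal B$ whose projection to $X$ gives measure zero to $\hat Z'$ whenever $Z\not\subseteq Z'$.
\end{lemma}

\begin{proof}
Let $P$ be a lift of $Z$, with stabilisers $\Delta\subset\Gamma$ and $G_P\subset G$. The orthogonal projection to the span of $P$ is self-adjoint, is not scalar, and commutes with $\Delta$. So the $L$-linear equations defining the traceless self-adjoint matrices which commute with $\iota(\Delta)$ have a non-zero solution. Applying $\sigma$ to a solution over $L$ gives a vector $v\in V'$ fixed by $\rho(\Delta)$.

Choose $g_0$ with $g_0P_2\subseteq P$. Push forward the invariant probability measure on $\Delta\backslash G_P$ by $\Delta h\mapsto\Gamma(hg_0,[v])$. The result is $H_2$-invariant. If $Z\not\subseteq Z'$, then almost no plane in $P$ lies in any of the countably many lifts of $Z'$.
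\end{proof}

\begin{lemma}\label{Avoid}
From a finite list $\mathcal Z$ of geodesic submanifolds one can compute an integer $B$ and a continuous function $f:X\to[0,B+2]$ with the following properties. The function equals $B+2$ on $\bigcup_{Z\in\mathcal Z}\hat Z$, and $\int f\,d\mu'\leq B$ for every $H_2$-invariant probability measure $\mu'$ which gives this union measure zero.
\end{lemma}

\begin{proof}
Let $P$ be a lift of a member of $\mathcal Z$. Let $\pi_P(g)$ be the restriction of $g$ to the span of $P_2$, followed by orthogonal projection to the positive definite space $P^\perp$. This vanishes exactly when $gP_2\subseteq P$. Its Hilbert--Schmidt norm is at least $\sinh d(go,P)$. Under $H_2$ it transforms as a vector in a sum of at most $n$ copies of $\R^{2,1}$.

We can compute an upper bound $B$, valid for all $g$, on the number of lifts with $|\pi_P(g)|\leq e^{T_0}$. Put
\[f_0(g)=\sum_P\max\big(0,|\pi_P(g)|^{-1/3}-1\big),\qquad f=\min(f_0,B+2).\]
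Let $\mathcal A$ be the operator which averages over right translation by $ka_{T_0}$, for $k\in\SO(2)$. Lemma \ref{Contraction} gives $\mathcal Af_0\leq\frac12f_0+\frac12B$. Hence $\mathcal A^jf\leq\min(2^{-j}f_0+B,B+2)$. As $f_0$ is finite $\mu'$-almost everywhere, integrating and letting $j\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Algorithm}]
We first find the hyperbolic structure. Enumerate the compact polyhedra in $\h^n$ with algebraic vertices and face pairings, and test each by Poincar\'e's polyhedron theorem \cite{EP}. In parallel, search for an isomorphism between the resulting group and $\pi_1(M)$. The search ends by Lemma \ref{Model}, and by Mostow rigidity it gives $\Gamma$ with algebraic entries.

Next we find $\sigma$. We search for a place, either finite or non-trivial on $L_0$, at which some element of $\Gamma$ has an eigenvalue of absolute value greater than $1$. This search ends because an unbounded absolutely irreducible group has unbounded traces. We can now compute, to any precision, with the compact space $\mathcal B$ and its $H_2$-action.

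A lift of a geodesic submanifold is spanned by fixed points of elements of $\Gamma$, so it is algebraic. We can therefore enumerate all geodesic submanifolds. We run through the algebraic subspaces and the finite subsets of $\Gamma$ preserving them, and check whether the resulting Dirichlet region in the subspace is compact. This gives an increasing sequence of finite lists $\mathcal Z$, starting with the empty list.

Fix algebraic elements $h_1,h_2$ which generate a dense subgroup of $H_2$. Fix also a computable dense family of continuous functions on $\mathcal B$. For each list, take $f$ and $B$ from Lemma \ref{Avoid}, and regard $f$ as a function on $\mathcal B$. A \emph{certificate} for the list is a pair $F_1,F_2$ from the family such that
\begin{equation}\label{Certificate}
f(y)+\sum_{i=1}^2\big(F_i(yh_i)-F_i(y)\big)>B+1\quad\text{for all }y\in\mathcal B.
\end{equation}
A true strict inequality on a compact space can be verified by a finite computation. We search for certificates for all the lists in parallel.

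Suppose that $\mathcal Z$ has a certificate. Then $\int f>B+1$ for every $H_2$-invariant probability measure on $\mathcal B$. By Lemmas \ref{Lift} and \ref{Avoid}, every geodesic submanifold lies in a member of $\mathcal Z$. Containment between two members can be decided, since only finitely many lifts pass through a given point. So we can output the maximal members and halt.

It remains to show that some list has a certificate. By Theorem \ref{Known}(1), some $\mathcal Z$ contains all the maximal submanifolds. By parts (2) and (3) and ergodic decomposition, every $H_2$-invariant probability measure on $\mathcal B$ projects into $\bigcup_{Z\in\mathcal Z}\hat Z$. So it gives $f$ the integral $B+2$.

If no continuous $F_1,F_2$ satisfied \eqref{Certificate}, then the Hahn--Banach theorem would give a probability measure invariant under $h_1$ and $h_2$ with $\int f\leq B+1$. This measure would be $H_2$-invariant, which is impossible. So suitable $F_1,F_2$ exist, and by density they can be chosen from our family. Hence the algorithm halts.
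\end{proof}

\end{document}
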